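# Equidistribution of Weierstrass points in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weierstrass points of a Riemann surface are nearly equidistributed for hyperbolic area whenever the injectivity radius is large on most of the surface. No spectral gap, systole bound or arithmetic structure is assumed. The theorem applies to the modular curves $X_0(N)$, $X_1(N)$ and $X(N)$, to random surfaces of large genus, and to every sequence that Benjamini–Schramm converges to the hyperbolic plane. On such surfaces, fixed points of automorphisms carry a vanishing proportion of the Weierstrass weight.

## 1. Introduction

A compact Riemann surface of genus $g\ge2$ has $g^3-g$ Weierstrass points, counted with weight. The classical way to locate some of them is the Schoeneberg–Lewittes theorem: if a nontrivial automorphism has at least five fixed points, then they are Weierstrass points. This motivates the study by Magaard and Waldecker [MW, HMW] of permutation groups whose nontrivial elements fix few points, recently extended to fixity four [BHMMW].

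We address the questions behind that programme. Where do the Weierstrass points lie, and how many of them are explained by automorphisms?

### Previous results

- **Weights.** Hurwitz showed that each weight is at most $g(g-1)/2$. For non-hyperelliptic surfaces with $g\ge11$, Kato [Kat] improved this to $(g^2-5g+10)/2$.
- **Automorphisms.** Transitivity on Weierstrass points is studied in [MV, LS, RS]. For example, Hurwitz surfaces with group $\mathrm{PSL}_2(q)$, $q>15$, have at least two orbits of Weierstrass points.
- **Modular curves.** There are results on when cusps are Weierstrass points, and on the reduction modulo $p$ of the Weierstrass points of $X_0(p)$ [Og, AO].
- **Distribution.** Mumford [Mu] and Neeman [Ne] proved that on a *fixed* surface the Weierstrass points of $L^{\otimes n}$, with $L$ ample, equidistribute for the Bergman measure as $n\to\infty$. Amini [Am] proved a non-archimedean analogue.

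The Mumford–Neeman theorem says nothing about the classical Weierstrass points, where the degree is only $2g-2$. I know of no earlier equidistribution theorem for these.

### Results

Let $\Gamma<\mathrm{PSL}_2(\mathbb R)$ be a lattice and let $Y=\Gamma\backslash\mathbb H$, with area form $dA$ and total area $|Y|$. Cusps and cone points are allowed. Let $X$ be the compact Riemann surface obtained by filling in the cusps, and let $g$ be its genus. Put
$$\operatorname{inj}(y)=\tfrac12\min_{\gamma\ne1}\operatorname{dist}(\tilde y,\gamma\tilde y),\qquad Y_R=\{y:\operatorname{inj}(y)\ge R\}.$$
Call $Y$ **$R$-thick** if $|Y_R|\ge(1-1/R)|Y|$. A sequence Benjamini–Schramm converges to $\mathbb H$ exactly when its terms are $R_n$-thick for some $R_n\to\infty$.

Let $L$ be a line bundle on $X$ of degree $d\ge2g-2$, and let $r=\dim H^0(X,L)$. If $a_0<\dots<a_{r-1}$ are the vanishing orders of its sections at $P$, the weight of $P$ is $w(P)=\sum_k(a_k-k)$. This is the order at $P$ of the Wronskian of a basis. Put $\mathcal W=\sum_Pw(P)\delta_P$.

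The classical case is $L=K_X$, where $r=g$ and $\mathcal W(X)=g^3-g$. For every other such $L$ we have $\mathcal W(X)=gr^2$.

**Theorem A.** *There are absolute constants $R_0$ and $C$ with the following property. If $Y$ is $R$-thick with $R\ge R_0$, then for every $L$ as above and every $\varphi:X\to[-1,1]$ that is $1$-Lipschitz on $Y$,*
$$\left|\frac1{\mathcal W(X)}\sum_Pw(P)\varphi(P)-\frac1{|Y|}\int_Y\varphi\,dA\right|\le C\sqrt{\frac{\log R}R}.$$

The metric has curvature $-1$ and is not rescaled, so this is equidistribution at unit scale.

Theorem A follows from a local statement, which holds even in the thin part. Let $\beta=\frac i2\sum_j\omega_j\wedge\bar\omega_j$ be the Bergman form, where the $\omega_j$ are a basis of holomorphic differentials orthonormal for $\frac i2\int\omega\wedge\bar\omega$. Its total mass is $g$.

**Theorem B.** *Under the same hypotheses, let $z:D\to\{|z|<1\}$ be any coordinate disc in $X$ of hyperbolic area at most $|Y|/R$. If $\varphi$ is supported in $|z|\le1/8$ and is $1$-Lipschitz in the coordinate $z$, then*
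$$\left|\frac1{r^2}\sum_Pw(P)\varphi(P)-\int\varphi\,\beta\right|\le C\sqrt{\frac{\log R}R}.$$
*Moreover, $w(P)\le Cr^2/R$ for every $P\in X$.*

We state the consequences for the classical Weierstrass points.

**Corollary 1 (modular curves).** *Let $N$ be large, let $\Gamma$ have finite index in $\Gamma_0(N)$, and let $\mathrm{pr}:X\to X(1)$ be the projection. If $\varphi:X(1)\to[-1,1]$ is $1$-Lipschitz on $Y(1)=\mathrm{PSL}_2(\mathbb Z)\backslash\mathbb H$, then*
$$\frac1{g^3-g}\sum_Pw(P)\varphi(\mathrm{pr}\,P)=\frac3\pi\int_{Y(1)}\varphi\,dA+O\left(\sqrt{\frac{\log\log N}{\log N}}\right).$$

**Corollary 2 (random surfaces).** *With probability tending to $1$ as $g\to\infty$, the Weierstrass points of a Weil–Petersson random surface of genus $g$ satisfy the conclusion of Theorem A with error $O(\sqrt{\log\log g/\log g})$.*

**Corollary 3 (automorphisms).** *If $Y$ is $R$-thick with $R\ge R_0$, the fixed points of all nontrivial automorphisms of $X$ together carry at most a proportion $C/R$ of the Weierstrass weight. Moreover, $\operatorname{Aut}(X)$ has at least $R/C$ regular orbits of Weierstrass points.*

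*In particular, there is an absolute upper bound for the systole of a closed hyperbolic surface whose automorphism group is transitive on its Weierstrass points. The principal congruence Hurwitz surfaces of large genus have at least $(\log g)/C$ regular orbits of Weierstrass points.*

Some hypothesis on $Y$ is necessary: on a hyperelliptic surface all the weight lies on the $2g+2$ fixed points of one involution. We do not claim that the rate is optimal.

### Method

The Wronskian at $x$ is the determinant of the map sending a section to its first $r$ Taylor coefficients at $x$. We estimate the singular values of this map in two ways. Section 3 shows that, on average over $x$, the smallest ones are not too small. Section 4 uses thickness to show that only $O(r/R)$ of them are small at all. Together these say that the Wronskian nearly attains an elementary upper bound at most points. In Section 5 this determines the Laplacian of its logarithm.

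**Notation.** The letter $C$ denotes absolute positive constants, and $R_0$ is taken sufficiently large. We write $\mathbb D_t=\{|z|<t\}$, $\mathbb D=\mathbb D_1$, and $d^2z$ for Lebesgue measure. We normalize $dd^cu=\frac1{2\pi}\Delta u\,d^2z$, so that $dd^c\log|z|=\delta_0$.

## 2. Green functions and the Bergman form

Let $\mu$ be a probability measure on $X$ with bounded density. Its Green function $G$ is symmetric and satisfies $dd^cG(x,\cdot)=\delta_x-\mu$. On a coordinate disc $D$, identified with $\mathbb D$, put
$$H(x,y)=G(x,y)-\log|x-y|,\qquad m(x)=H(x,x).$$
The constants in the next lemma do not depend on $X$. This is why no spectral gap is needed.

**Lemma 1.**

(a) *For each $P\in X$ there is $c\in\mathbb R$ with $\int_{\mathbb D}|G(P,z)-c|\,d^2z\le C$.*

(b) *If $\mu\le B\,d^2z$ on $D$, then $m$ is $C(1+B)$-Lipschitz on $\mathbb D_{3/4}$. If $\mu(D)=0$, then $H$ is harmonic in each variable, and its first and second derivatives are bounded by $C$ on $\mathbb D_{3/4}\times\mathbb D_{3/4}$.*

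(c) $dd^cm=2\beta-2\mu$.

*Proof.* (a) Let $u=G(P,\cdot)$ and let $c$ be a median of $u$ on $\mathbb D$. For either sign and any $T>0$, put $u_T=\min\{T,(\pm(u-c))_+\}$. This function is Lipschitz on $X$, and integration by parts gives
$$\int_X|\nabla u_T|^2=2\pi\left|u_T(P)-\int u_T\,d\mu\right|\le2\pi T.$$
It vanishes on at least half of $\mathbb D$, so the Sobolev–Poincaré inequality gives $\int_{\mathbb D}u_T^4\,d^2z\le CT^2$. Thus $\{z\in\mathbb D:|u-c|\ge T\}$ has area at most $C/T^2$. Integrate in $T$.

(b) By (a), $H(x,\cdot)$ differs from a constant by at most $C$ in $L^1(\mathbb D)$. Its Laplacian is bounded by $2\pi B$. Interior estimates bound its gradient by $C(1+B)$ on $\mathbb D_{7/8}$, and the other variable is handled by symmetry. If $\mu(D)=0$, the first derivatives are bounded and harmonic in each variable, so the second derivatives are bounded on the smaller bidisc.

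(c) For $g\ge1$ and $\mu=\beta/g$, this is Arakelov's theorem that the metric $\|dz\|=e^{-m}$ on $K_X$ has curvature form $(2g-2)\mu$ [Ar]. For $g=0$ and the round measure it follows from $m=-\log(1+|z|^2)+\text{const}$.

Replacing $\mu$ by $\mu'$ changes $G$ by $a(x)+a(y)$, where $dd^ca=\mu-\mu'$. This preserves the identity. ∎

The next lemma is a quantitative form of Kazhdan's theorem on towers of coverings [Kaz].

**Lemma 2.** *If $Y$ is $R$-thick with $R\ge2$, then $\theta=\beta-dA/4\pi$ has total variation at most $C|Y|/R$.*

*Proof.* Since $Y$ contains an embedded ball of radius $R$, we have $|Y|\ge2\pi(\cosh R-1)$. Gauss–Bonnet gives $\theta(X)=g-|Y|/4\pi\le1$.

Take $\mu$ to be normalized area on $Y_1$, and write $dA=e^{2\alpha}d^2z$ locally. Away from cusps and cone points, the function $u=m-\alpha$ is independent of the coordinate. By Lemma 1(c), it satisfies $dd^cu=2(\theta-\mu)$. Lemma 1(b), applied to balls of radius $1$, bounds its hyperbolic gradient by $C$ on $Y_1$.

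Let $\chi=\min\{1,(\operatorname{inj}-1)_+\}$. This function is $1$-Lipschitz, is supported in $Y_1$, and equals $1$ on $Y_R$. Integration by parts gives
$$\left|\int\chi\,\theta\right|\le1+C\int|\nabla\chi|\,dA\le C|Y|/R.$$
Together with $\theta(X)\le1$ and $\int(1-\chi)\,dA\le|Y|/R$, this yields
$$\int(1-\chi)\beta\le C|Y|/R,\qquad \theta(X)\ge-C|Y|/R.$$

The value of $\beta$ at a point is the largest value there of $\frac i2\omega\wedge\bar\omega$ over unit holomorphic differentials $\omega$. The mean value inequality therefore gives $\beta\le\coth^2(t/2)\,dA/4\pi$ on $Y_t$. Using $t=1$ and $t=R$, we obtain
$$\theta^+(X)\le\int(1-\chi)\beta+C|Y_1\setminus Y_R|+Ce^{-R}|Y|\le C|Y|/R.$$
The total variation is $2\theta^+(X)-\theta(X)$, which proves the lemma. ∎

For $R\ge R_0$, Lemma 2, Riemann–Roch and Gauss–Bonnet give
$$r\ge g-1\ge\frac{|Y|}{8\pi}\ge\frac{e^R}C,\qquad 0\le d-r\le g-1\le\frac{|Y|}{4\pi},\qquad d\le2r.\tag{1}$$

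## 3. A lower bound for jets

This section concerns only holomorphic functions on a disc. We use the following result.

**Theorem (Karp–Purbhoo [KP, Theorem 1.3(v)]).** *Let $f_1,\dots,f_r\in\mathbb C[u]$ be linearly independent, with Wronskian proportional to $\prod_{i=1}^n(u+z_i)$. For a partition $\lambda$, with irreducible character $\chi^\lambda$, define*
$$\Theta^\lambda=\sum_{\substack{E\subseteq\{1,\dots,n\}\\|E|=|\lambda|}}\ \Big(\prod_{i\notin E}z_i\Big)\sum_{\sigma\in\mathfrak S_E}\chi^\lambda(\sigma)\,\sigma\ \in\ \mathbb C[\mathfrak S_n].$$
*These operators have a common eigenvector in an irreducible representation of $\mathfrak S_n$ with the following property. For $\lambda$ with at most $r$ parts, the eigenvalues are, up to a common nonzero factor, the Plücker coordinates $\det\big(f_i^{(k_l)}(0)\big)_{i,l}$, where $k_l=\lambda_{r+1-l}+l-1$.*

Taking operator norms gives a bound on minors. Eremenko and Zhang [EZ] have derived estimates of this kind from the same theorem, for use in value distribution theory.

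**Lemma 3.** *Let $f_1,\dots,f_r$ be linearly independent polynomials whose Wronskian does not vanish at $x$. Let $S(x)=\sum|x-\xi|^{-1}$, summed over the roots $\xi$ of the Wronskian with multiplicity. For a set $I=\{k_1<\dots<k_r\}$ of nonnegative integers, put*
$$D_I=\det\big(f_i^{(k_l)}(x)/k_l!\big),\qquad k=\sum_l(k_l-l+1).$$
*Then, with $I_0=\{0,\dots,r-1\}$, we have $|D_I/D_{I_0}|\le S(x)^k/k!$.*

*Proof.* Translate so that $x=0$, and let $\lambda$ be the partition of $k$ corresponding to $I$. We have $\Theta^\emptyset=\prod z_i$. In a unitary representation, each inner sum in $\Theta^\lambda$ is $k!/\chi^\lambda(1)$ times an orthogonal projection. Frobenius's degree formula says that
$$\frac{k!}{\chi^\lambda(1)}=\frac{\prod_lk_l!}{\prod_{l<l'}(k_{l'}-k_l)}.$$
Bound the eigenvalue of $\Theta^\lambda$ by its norm, and cancel $\prod_lk_l!$. This gives
$$\left|\frac{D_I}{D_{I_0}}\right|\le\frac{\prod_l(l-1)!}{\prod_{l<l'}(k_{l'}-k_l)}\sum_{|E|=k}\prod_{i\in E}|z_i|^{-1}.$$
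The fraction is at most $1$, because $k_{l'}-k_l\ge l'-l$. The sum is at most $S(0)^k/k!$. ∎

For $f$ holomorphic on $\mathbb D$, let $\|f\|^2$ be the mean of $|f|^2$ on $|z|=3/4$. Define
$$T_n(x)f=\big(f^{(k)}(x)/k!\big)_{0\le k<n}\in\mathbb C^n.$$

**Proposition 4.** *Let $V$ be an $r$-dimensional space of holomorphic functions on $\mathbb D$. Suppose that for every nonzero $f\in V$ there is $c\in\mathbb R$ with*
$$\int_{\mathbb D}\big|\log|f|-c\big|\,d^2z\le Br.\tag{2}$$
*Let $s_1(x)\le\dots\le s_r(x)$ be the singular values of $T_r(x):(V,\|\cdot\|)\to\mathbb C^r$. Then*
$$\int_{\mathbb D_{1/4}}\log^+\frac1{s_j(x)}\,d^2x\le C_B\,r\log\frac{2r}j\qquad(1\le j\le r).$$

*Proof.* Constants in this proof depend only on $B$, and $x$ lies in $\mathbb D_{1/4}$.

*Step 1: a longer jet controls the function.* On $|z|\le1/2$ we have $|f|\le2\|f\|$, so $|f^{(k)}(x)/k!|\le2\cdot4^k\|f\|$.

By (2) and subharmonicity, $\log\|f\|\le c+Cr$. Also by (2), the mean of $\log|f|$ on $|z-x|\le1/8$ is at least $c-Cr$. Hence, for every $n$,
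$$e^{-Cr}\|f\|\le\max_{|z-x|\le1/8}|f|\le2\|T_n(x)f\|+4\cdot2^{-n}\|f\|.$$
So there are an integer $b\ge2$ and a constant $C_1$ such that
$$\|T_{br}(x)f\|\ge e^{-C_1r}\|f\|\qquad(f\in V).\tag{3}$$

*Step 2: truncation, at a degree depending on $j$.* Fix $j$ and $t\ge1$. Put $q=tr/j\ge1$ and $n=\lceil Aq\rceil r$, where the large constant $A$ will be chosen below.

Let $\tilde f$ be the Taylor polynomial of $f$ at $0$ of degree less than $n$, and put $\tilde T_k(x)f=T_k(x)\tilde f$. On $|z|\le1/2$ we have $|f-\tilde f|\le2(2/3)^n\|f\|$. Therefore
$$\|T_{br}(x)-\tilde T_{br}(x)\|\le\delta:=2\cdot4^{br}(2/3)^{Aqr}.$$
For large $A$ we have $\delta\le\frac12e^{-C_1r}$. Then (3) holds for $\tilde T_{br}(x)$ with an extra factor $\frac12$. In particular $f\mapsto\tilde f$ is injective on $V$.

The Wronskian of the truncated space has at most $rn$ roots. For every $\xi\in\mathbb C$ we have $\int_{\mathbb D_{1/4}}|x-\xi|^{-1}d^2x\le2$. So, outside a set of area at most $2/t$, the point $x$ is not a root and $S(x)\le trn$. Fix such an $x$.

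*Step 3: minors.* Consider the $br\times r$ matrix
$$Q=\tilde T_{br}(x)\,\tilde T_r(x)^{-1}.$$
Its first $r$ rows form the identity matrix. Thus each $j\times j$ minor of $Q$ is zero or equals $\pm D_I/D_{I_0}$, where $I\subset\{0,\dots,br-1\}$ has at most $j$ elements outside $I_0$. For such $I$, the integer $k$ in Lemma 3 is at most $k_0=jbr$.

We have $S(x)/k_0\le Aq^2$ and $k_0^k/k!\le e^{k_0}$. By Lemma 3, every $j\times j$ minor of $Q$ is therefore at most $(2eAq^2)^{jbr}$ in absolute value. There are at most $(br)^{2j}$ such minors, so
$$\|\textstyle\bigwedge^jQ\|^{1/j}\le br\,(2eAq^2)^{br}.$$

Let $\tilde s_j$ be the $j$-th smallest singular value of $\tilde T_r(x)$. By Step 2, $Q$ has $j$ singular values that are at least $e^{-C_1r}/(2\tilde s_j)$. It follows that
$$\tilde s_j\ge(C_2Aq^2)^{-br},$$
with $C_2$ independent of $A$.

*Step 4: removing the truncation.* Choose $A$ so large that also $\delta\le\frac12(C_2Aq^2)^{-br}$ for all $q,r\ge1$. This is possible because $(2/3)^{Aq}$ decays exponentially in $Aq$. Since $s_j(x)\ge\tilde s_j-\delta$, we get
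$$\log\frac1{s_j(x)}\le Cr\Big(\log\frac{2r}j+\log t\Big)$$
outside a set of area at most $2/t$. This holds for every $t\ge1$, and integrating the tail bound proves the proposition. ∎

## 4. Few singular values are small

Assume the hypotheses of Theorem B. Put $\varepsilon=1/R$ and $V=H^0(X,L)$.

From now on, $\mu$ is normalized hyperbolic area on the compact set $\Sigma=Y_R\setminus D$. Thus $\mu(D)=0$ and $|\Sigma|\ge(1-2\varepsilon)|Y|$.

Give $L$ a continuous Hermitian metric with curvature $d\cdot\mu$. For nonzero $f\in V$, this means that
$$\log|f|=\sum_{P\in\operatorname{div}f}G(P,\cdot)+\text{const}.$$
The metric is flat on $D$, so $L$ has a holomorphic frame of length $1$ there. We use it to regard $V$ as a space of functions on $\mathbb D$. By Lemma 1(a) and $d\le2r$, condition (2) holds with an absolute $B$.

### Adapted coordinates

For $x\in\mathbb D_{1/4}$, let $h_x$ be the holomorphic function on $\mathbb D$ with $\operatorname{Re}h_x=H(x,\cdot)-m(x)$ and $h_x(x)=0$. Put
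$$\zeta_x(z)=\rho^{-1}(z-x)e^{h_x(z)}.$$
By Lemma 1(b), we can fix an absolute $\rho\in(0,1/8)$ such that $|\rho\zeta_x'-1|\le1/4$ on $|z-x|\le2\rho$. On that disc $\zeta_x$ is injective, and its image contains a neighbourhood of $\overline{\mathbb D}$. Let $\Omega_x$ be the part of the disc where $|\zeta_x|\le1$.

We have $|\zeta_x|\le5/8$ on $|z-x|\le\rho/2$, and
$$\log|\zeta_x|=G(x,\cdot)-m(x)-\log\rho.\tag{4}$$

Expand $f\in V$ as $\sum_kc_k\zeta_x^k$ on $\Omega_x$, and define
$$\|f\|_x^2=\sum_{k\ge0}|c_k|^2,\qquad J_xf=(c_0,\dots,c_{r-1}).$$
Let $\sigma_1(x)\le\dots\le\sigma_r(x)\le1$ be the singular values of $J_x:(V,\|\cdot\|_x)\to\mathbb C^r$.

**Proposition 5.** *For every $x\in\mathbb D_{1/4}$, at most $C\varepsilon r$ of the numbers $\sigma_j(x)$ are less than $e^{-\varepsilon r}$.*

*Proof.* Let $U\subset V$ be a subspace on which $\|J_xf\|\le e^{-\varepsilon r}\|f\|_x$. We must bound $\dim U$. The idea is that elements of $U$ behave as if they vanished to order $a=(1-\varepsilon)r$ at $x$.

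*Step 1: a weight.* Let $E=\{y\in\Omega_x:|\zeta_x(y)|\le e^{-\varepsilon}\}$. Define
$$\psi=-\varepsilon\ \text{ on }E,\qquad \psi=G(x,\cdot)-m(x)-\log\rho\ \text{ on }X\setminus E.$$
By (4), $\psi$ is continuous and vanishes on $\partial\Omega_x$.

For nonzero $f\in U$, put $p_f=|f|^2e^{-2a\psi}$ and $M=\max_Xp_f$. Considering $\partial\Omega_x$ shows that $M\ge\|f\|_x^2$.

On $E$, apply Cauchy–Schwarz separately to the terms with $k<r$ and $k\ge r$. This gives
$$|f|\le\frac{\|J_xf\|+e^{-\varepsilon r}\|f\|_x}{\sqrt{1-e^{-2\varepsilon}}}\le2\varepsilon^{-1/2}e^{-\varepsilon r}\|f\|_x.$$
Hence $p_f\le\tau M/2$ on $E$, where
$$\tau=8\varepsilon^{-1}e^{-2\varepsilon^2r}.$$
By (1), $\tau<1$ when $R_0$ is large.

Put $v=\log\max\{p_f,\tau M\}$. This function is continuous, and it is constant near $E$. Outside $E$ we have $dd^c\log p_f\ge-2(d-a)\mu$, and $d\ge a$. Therefore
$$dd^cv\ge-2(d-a)\mu\quad\text{on all of }X.\tag{5}$$
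In particular $v$ is subharmonic off $\Sigma$. By the maximum principle, $v(y)=\log M$ for some $y\in\Sigma$. This disposes of the thin part of the surface.

*Step 2: a mean value inequality.* By (1),
$$\frac{4\pi(d-a)}{|\Sigma|}\le\frac{1+4\pi\varepsilon r/|Y|}{1-2\varepsilon}\le1+\kappa,\qquad\text{where }\kappa=\frac{C_3\varepsilon r}{|Y|}.$$
Here $C_3$ is an absolute constant, chosen large enough that also $\kappa\ge2\varepsilon$. So (5) gives $dd^cv\ge-(1+\kappa)\,dA/2\pi$.

The ball of radius $R$ about $y$ is embedded. In a Poincaré coordinate $t$ centred at $y$, we have $dd^c\log(1-|t|^2)=-dA/2\pi$. Thus $v-(1+\kappa)\log(1-|t|^2)$ is subharmonic on the ball. The mean of $e^v$ on each circle about $y$ in this ball is therefore at least $M(1-|t|^2)^{1+\kappa}$.

Integrating over the ball gives
$$\int_Ye^v\,dA\ge\frac{4\pi M}\kappa\Big(1-\cosh(R/2)^{-2\kappa}\Big)\ge\frac{2M}\kappa.$$
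The last inequality uses $2\kappa\log\cosh(R/2)\ge\kappa R/2\ge1$.

On the other hand, $e^v\le p_f+\tau M$. Since $r\ge e^R/C$, for large $R_0$ we have
$$\kappa\tau|Y|=8C_3\,r\,e^{-2r/R^2}\le1.$$
We conclude that
$$\max_Xp_f\le\kappa\int_Yp_f\,dA\qquad(f\in U).\tag{6}$$

*Step 3: the dimension.* Choose a basis $f_i$ of $U$ that is orthonormal for the Hermitian form $\int p_f\,dA$. At each point, $\sum_ip_{f_i}$ is the maximum of $p_f$ over unit vectors $f\in U$. By (6) it is at most $\kappa$. Integrating gives $\dim U\le\kappa|Y|=C_3\varepsilon r$. ∎

## 5. Proofs of the theorems

Keep the notation of Section 4, and put
$$\eta=\sqrt{\frac{\log R}R},\qquad \ell(x)=\sum_{j=1}^r\log\frac1{\sigma_j(x)}\ge0.$$

We first compare the two jet maps. We have $\|f\|_x\le2\|f\|$. The vector $T_r(x)f$ depends only on $\sum_{k<r}c_k\zeta_x^k$, which is bounded by $2\|J_xf\|$ on $|z-x|\le\rho/2$. Cauchy's estimate gives $\|T_r(x)f\|\le e^{Cr}\|J_xf\|$. Hence $\sigma_j(x)\ge e^{-Cr}s_j(x)$.

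Propositions 4 and 5 now give the key estimate:
$$\int_{\mathbb D_{1/4}}\ell(x)\,d^2x\le\varepsilon r^2+\sum_{j\le C\varepsilon r}Cr\log\frac{2r}j\le Cr^2\eta^2.\tag{7}$$

For a basis $f_i$ of $V$, let $W=\det(f_i^{(k)}/k!)_{1\le i\le r,\ 0\le k<r}$, and define
$$F=\log|W|-\binom r2m.$$
A change of basis changes $F$ by a constant. By Lemma 1(c),
$$dd^cF=\mathcal W-r(r-1)\beta\quad\text{on }D.\tag{8}$$

**Lemma 6.** *If $x\in\mathbb D_{1/4}$, $W(x)\ne0$ and $|x'-x|\le\rho/2$, then*
$$F(x')-F(x)\le\ell(x)+Cr^2|x'-x|^2.$$

*Proof.* Take the basis to be orthonormal for $\|\cdot\|_x$. Let $\widehat W$ be the determinant formed in the same way in the coordinate $\zeta=\zeta_x$. Then
$$W=(\widehat W\circ\zeta_x)\,(\zeta_x')^{\binom r2},\qquad |\widehat W(0)|=e^{-\ell(x)}.$$

For any $r$ orthonormal functions in the Hardy space of $\mathbb D$, this determinant at $0$ has absolute value at most $1$. If $\gamma$ is an automorphism of $\mathbb D$, the map $f\mapsto(f\circ\gamma)\sqrt{\gamma'}$ is unitary on the Hardy space. It replaces $\widehat W$ by $(\widehat W\circ\gamma)(\gamma')^{r^2/2}$. Taking $\gamma(0)=\zeta$, we obtain
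$$|\widehat W(\zeta)|\le(1-|\zeta|^2)^{-r^2/2}.$$
Consequently
$$\log\left|\frac{W(x')}{W(x)}\right|\le\ell(x)+Cr^2|x'-x|^2+\binom r2\log\left|\frac{\zeta_x'(x')}{\zeta_x'(x)}\right|.$$

Finally, Lemma 1(b) and the symmetry of $H$ give
$$\begin{aligned}\log\left|\frac{\zeta_x'(x')}{\zeta_x'(x)}\right|&=\operatorname{Re}h_x(x')+\log|1+(x'-x)h_x'(x')|\\&=2\big(H(x,x')-H(x,x)\big)+O(|x'-x|^2)\\&=m(x')-m(x)+O(|x'-x|^2).\end{aligned}$$
Substituting this proves the lemma. ∎

### Proof of Theorem B

We may assume $\eta\le\min\{\rho/2,1/100\}$. Apply Lemma 6 in both directions and use (7). For $|h|\le\eta$ this gives
$$\int_{\mathbb D_{1/5}}|F(x+h)-F(x)|\,d^2x\le Cr^2\eta^2.$$

Let $k_\eta$ be a standard radial mollifier supported in $|h|\le\eta$. Since $\int\nabla k_\eta=0$ and $\int|\nabla k_\eta|\le C/\eta$, it follows that
$$\int_{\mathbb D_{1/5}}|\nabla(F*k_\eta)|\,d^2x\le Cr^2\eta.$$
For any $1$-Lipschitz $\varphi$ supported in $\mathbb D_{1/5}$, integration by parts and (8) therefore give
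$$\left|\int(\varphi*k_\eta)\,d\mathcal W-r(r-1)\int(\varphi*k_\eta)\,\beta\right|\le Cr^2\eta.\tag{9}$$

The mean value inequality in $D$ gives $\beta(\mathbb D_{1/4})\le C$. Applying (9) to a fixed cutoff function then shows that $\mathcal W(\mathbb D_{1/7})\le Cr^2$.

If $\varphi$ is supported in $|z|\le1/8$, then $\varphi-\varphi*k_\eta$ is supported in $\mathbb D_{1/7}$ and is bounded by $\eta$. So we may replace $\varphi*k_\eta$ by $\varphi$ in (9). Since $1/r\le C\eta$, we may also replace $r(r-1)$ by $r^2$. This proves the first assertion.

For the second, take a sufficiently small coordinate disc centred at $P$. The number of vanishing orders at $P$ that are at least $r$ equals $\dim\ker J_0$. By Proposition 5 this is at most $C\varepsilon r$. Each of these orders is at most $d\le2r$, and the remaining orders sum to at most $\binom r2$. Hence $w(P)\le C\varepsilon r^2$. ∎

### Proof of Theorem A

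Fix a small absolute $\delta_0>0$, and let $\{y_i\}$ be a maximal $\delta_0$-separated subset of $Y_1$. It has at most $C|Y|$ elements. Put
$$b_i=\big(2-\operatorname{dist}(\cdot,y_i)/\delta_0\big)_+,\qquad \chi_i=\frac{b_i}{\max\{1,\sum_jb_j\}},\qquad \chi=\sum_i\chi_i.$$
The supports have bounded overlap, so each $\chi_i$ is $C$-Lipschitz. Also $0\le\chi\le1$, and $\chi=1$ on $Y_1$.

The ball of radius $1$ about $y_i$ is a coordinate disc of area at most $|Y|/R$. If $\delta_0$ is small enough, $\chi_i$ is supported in $|z|\le1/8$. Apply Theorem B to each $\varphi\chi_i$, sum over $i$, and use Lemma 2 and $|Y\setminus Y_1|\le|Y|/R$. We obtain
$$\left|\frac1{r^2}\int\varphi\chi\,d\mathcal W-\frac1{4\pi}\int_Y\varphi\,dA\right|\le C\eta|Y|.\tag{10}$$

By Lemma 2 again,
$$\frac{\mathcal W(X)}{r^2}=g+O(1)=\frac{|Y|}{4\pi}\big(1+O(1/R)\big).\tag{11}$$
Comparing (11) with the case $\varphi=1$ of (10) gives $r^{-2}\int(1-\chi)\,d\mathcal W\le C\eta|Y|$. So the factor $\chi$ may be removed from (10). Dividing by (11) proves the theorem. ∎

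## 6. Proofs of the corollaries

**Corollary 1.** Thickness passes to finite covers, and $\varphi\circ\mathrm{pr}$ is $1$-Lipschitz. So it suffices to show that $\Gamma_0(N)\backslash\mathbb H$ is $R$-thick for $R=\frac1{30}\log N$ and large $N$. Bounds of this kind are standard, and we include a proof.

Identify the cosets of $\Gamma_0(N)$ with $\mathbb P^1(\mathbb Z/N)$. Let $z$ lie in the standard fundamental domain with $\operatorname{Im}z\le e^R$. This excludes area $e^{-R}$.

A point above $z$ has injectivity radius less than $R$ only if its coset is fixed by some $h\ne1$ in $\mathrm{PSL}_2(\mathbb Z)$ with $\operatorname{dist}(z,hz)<2R$. Such an $h$ has entries $O(e^{2R})$, so there are $O(e^{8R})$ possibilities. The cosets fixed by $h$ are zeros of a nonzero binary quadratic form with integer coefficients $O(e^{2R})$.

A primitive quadratic form vanishes on a proportion at most $4p^{-k/2}$ of $\mathbb P^1(\mathbb Z/p^k)$. To see this, factor it into two primitive linear forms over an extension of $\mathbb Q_p$. On either standard chart $\mathbb Z_p$, the set where a given factor has absolute value at most $p^{-k/2}$ has diameter, and hence measure, at most $p^{-k/2}$.

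Divide our form by its content and apply the Chinese remainder theorem. If $\omega(N)$ is the number of prime factors of $N$, then each $h$ fixes a proportion
$$O\big(4^{\omega(N)}e^RN^{-1/2}\big)=O\big(e^RN^{-1/3}\big)$$
of the cosets. So the proportion of the area with injectivity radius less than $R$ is
$$O\big(e^{-R}+e^{9R}N^{-1/3}\big)=O\big(N^{-1/30}\big).$$
This is less than $1/R$ for large $N$. ∎

**Corollary 2.** Monk [Mo, Corollary 3], following Mirzakhani, proved that with probability tending to $1$ the points of injectivity radius less than $\frac16\log g$ form a proportion $O(g^{-1/3})$ of the area. Apply Theorem A with $R=\frac16\log g$. ∎

**Corollary 3.** Hurwitz's bound gives $|\operatorname{Aut}(X)|\le84(g-1)$. By Riemann–Hurwitz, the number of points with nontrivial stabilizer is at most
$$2g-2+2|\operatorname{Aut}(X)|\le170(g-1).$$
By Theorem B, every point has weight at most $Cg^2/R$. So these points carry at most a proportion $C/R$ of the total weight $g^3-g$, and the same is true of each single orbit. For large $R_0$, the regular orbits carry at least half of the weight. Hence at least $R/C$ of them consist of Weierstrass points.

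A closed surface with systole at least $2R$ is $R$-thick, which gives the statement about transitivity. The principal congruence covers of the $(2,3,7)$ orbifold have systole at least $\frac43\log g-O(1)$ by [KSV], which gives the last statement. ∎

## References

[AO] S. Ahlgren, K. Ono, *Weierstrass points on $X_0(p)$ and supersingular $j$-invariants*, Math. Ann. 325 (2003).

[Am] O. Amini, *Equidistribution of Weierstrass points on curves over non-Archimedean fields*, arXiv:1412.0926.

[Ar] S. Arakelov, *Intersection theory of divisors on an arithmetic surface*, Math. USSR Izv. 8 (1974).

[BHMMW] B. Baumeister, P. Hähndel, K. Magaard, C. Möller, R. Waldecker, *Finite permutation groups that act with fixity 4*, arXiv:2609.00733.

[EZ] A. Eremenko, T. Zhang, *Holomorphic curves of finite lower order with few inflection points*, arXiv:2609.38032.

[HMW] P. Hähndel, C. Möller, R. Waldecker, *Corrigendum to "Transitive permutation groups with trivial four point stabilizers"*, arXiv:2607.10710.

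[Kat] T. Kato, *Non-hyperelliptic Weierstrass points of maximal weight*, Math. Ann. 239 (1979).

[Kaz] D. Kazhdan, *On arithmetic varieties*, in Lie Groups and Their Representations (Budapest, 1971), 1975.

[KP] S. N. Karp, K. Purbhoo, *Universal Plücker coordinates for the Wronski map and positivity in real Schubert calculus*, arXiv:2309.04645.

[KSV] M. Katz, M. Schaps, U. Vishne, *Logarithmic growth of systole of arithmetic Riemann surfaces along congruence subgroups*, J. Differential Geom. 76 (2007).

[LS] Z. Laing, D. Singerman, *Transitivity on Weierstrass points*, Ann. Acad. Sci. Fenn. Math. 37 (2012).

[Mo] L. Monk, *Benjamini–Schramm convergence and spectrum of random hyperbolic surfaces of high genus*, arXiv:2002.00869.

[Mu] D. Mumford, *Curves and Their Jacobians*, University of Michigan Press, 1975.

[MV] K. Magaard, H. Völklein, *On Weierstrass points of Hurwitz curves*, J. Algebra 300 (2006).

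[MW] K. Magaard, R. Waldecker, *Transitive permutation groups with trivial four point stabilizers*, arXiv:1411.7575.

[Ne] A. Neeman, *The distribution of Weierstrass points on a compact Riemann surface*, Ann. of Math. 120 (1984).

[Og] A. P. Ogg, *On the Weierstrass points of $X_0(N)$*, Illinois J. Math. 22 (1978).

[RS] S. Reyes-Carocca, P. Speziali, *Infinitely many Riemann surfaces with transitive action on Weierstrass points*, arXiv:2211.08164.
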